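# Strong Solutions of the Scaling-Critical Fractional KPZ and Stochastic Burgers Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the fractional KPZ equation
$$(\partial_t+\Lambda^\gamma)h=\tfrac12|\nabla h|^2+\lambda\Lambda^{-\alpha}\xi$$
in dimension $d\ge1$ at the exponent $\alpha=(d+4-3\gamma)/2$, where it is scale invariant. For $4/3<\gamma<\min\{2,(d+4)/3\}$ and small fixed $\lambda$, we prove that the renormalized mollified solutions converge in $L^2(\Omega)$, globally in time and from every continuous initial condition. On $\mathbb R^d$ the flat solution is self-similar and non-Gaussian. For $d=1$ this solves the fractional stochastic Burgers equation at small coupling on the critical segment $\alpha=(5-3\gamma)/2$, $4/3<\gamma<5/3$. The proof is an induction over scales based on the comparison principle and Galilean invariance. It needs no tree expansion, invariant measure or Cole–Hopf transform.

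## 1. Introduction

The fractional KPZ equation describes a randomly growing interface that relaxes through long jumps:
$$(\partial_t+\Lambda^\gamma)h=\tfrac12|\nabla h|^2+\lambda\Lambda^{-\alpha}\xi,\qquad 1<\gamma<2.\tag{1.1}$$
Here $\Lambda=(-\Delta)^{1/2}$, $\xi$ is white noise on $\mathbb R\times\mathbb T^d$, and $\Lambda^{-\alpha}$ annihilates the zero mode. For $d=1$, the field $u=\frac12\partial_xh$ solves, with another white noise, the fractional stochastic Burgers equation
$$(\partial_t+\Lambda^\gamma)u=\partial_x(u^2)+\tfrac\lambda2|\partial_x|^{1-\alpha}\xi.\tag{1.2}$$

The zoom $h\mapsto K^{2-\gamma}h(K^{-\gamma}t,x/K)$ preserves the deterministic equation and multiplies $\lambda$ by $K^{\alpha_c-\alpha}$, where $\alpha_c=(d+4-3\gamma)/2$. The pathwise theories of singular SPDEs require $\alpha>\alpha_c$, so that the coupling vanishes at small scales. We treat the critical case
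$$\alpha=\frac{d+4-3\gamma}{2},\qquad \frac43<\gamma<\min\Big\{2,\frac{d+4}3\Big\},\tag{1.3}$$
in which the nonlinearity is equally strong at all scales. Throughout,
$$\chi=2-\gamma,\qquad a=d-2\alpha=3\gamma-4.$$
The forcing has spatial covariance of order $|x|^{-a}$. The bounds $4/3$ and $(d+4)/3$ say that $0<a<d$: in space, the forcing is a distribution, but it is smoother than white noise.

### 1.1. Related Literature

Our starting point is the work of Ji [Ji26], who proves pathwise a priori estimates for (1.2) when $\alpha-\alpha_c>\max\{1-\gamma/2,\gamma/6\}$ and asks whether such bounds survive in more singular regimes. Local theories for subcritical equations are developed in [Hai14, GIP15, Kup16]. With Laplacian dissipation, the comparison principle has recently given global existence in the full subcritical regime [ES26, SS26]. None of these methods reaches $\alpha=\alpha_c$.

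The point $(d,\gamma)=(1,3/2)$ of (1.3) is special, because white noise is invariant for (1.2). Stationary energy solutions were constructed in [GJ13] and derived from particle systems in [Set16, GJ18]. The closest result to ours is that of Gräfner, Perkowski and Popat [GPP24]. At this point they prove uniqueness in law, at every coupling, for initial laws with an $L^2$ density with respect to white noise. Their solutions are probabilistically weak, and their argument depends on the Gaussian invariant measure.

Other critical equations have been studied with a logarithmically vanishing coupling [CGT23, DHL25], or through a linear equation and its logarithm [MT04, CSZ23, B+26]. Equation (1.1) was analyzed by physical methods in [Kat03]. The principle that Galilean invariance protects the nonlinearity from renormalization is classical [MHKZ89].

Several ideas below are borrowed. Renormalizing a weak random environment scale by scale goes back to Bricmont and Kupiainen [BK91]; see [ABK26] for a self-similar environment. Deriving regularity from closeness to a limit equation is the method of Avellaneda and Lin [AL87]. Using one long jump to reduce oscillation follows Silvestre [Sil11].

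### 1.2. Outline and Main Result

Let $\mathcal M$ be a set of smooth functions of unit mass, supported in the unit ball and bounded in every $C^k$. For $\varphi\in\mathcal M$, put $\varphi_\varepsilon=\varepsilon^{-d}\varphi(\cdot/\varepsilon)$ and consider
$$(\partial_t+\Lambda^\gamma)h^\varepsilon=\tfrac12|\nabla h^\varepsilon|^2-C_\varepsilon+\lambda\,\varphi_\varepsilon*\Lambda^{-\alpha}\xi,\qquad h^\varepsilon(0)=h_0.\tag{1.4}$$

*Step 1: A priori estimates.* We assume that at all smaller scales the flow is close to the deterministic flow, up to a constant. From this we deduce Hölder bounds for the solution and its linearization. The bounds are polynomial in the size of the data, which controls the regions where the noise is large.

*Step 2: Changing the mollifier.* Let $E$ be the change in the centered solution caused by changing the mollifier during a time interval. We show that $E$ is smooth and almost local as a function of the data, with constants proportional to its own size.

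*Step 3: Contraction.* We split $E$ into contributions of smaller blocks. Their fluctuations average out because $a<d$. Their means are negligible because Galilean invariance makes them vanish on affine data. This gives $E=O(\varepsilon^\eta)$, which restores the assumption of Step 1 at the next scale.

**Theorem 1.1 (Strong solutions at criticality).** *Assume (1.3). There are $\lambda_0,\eta_1,N>0$, depending only on $d,\gamma,\mathcal M$, such that the following holds for $0<\lambda\le\lambda_0$.*

1. *There are constants $C_\varepsilon$ such that, for all $h_0\in C(\mathbb T^d)$ and $T<\infty$,*
$$h^\varepsilon\to h\quad\text{in }L^2\big(\Omega;C([0,T]\times\mathbb T^d)\big).$$
*The limit does not depend on $\varphi\in\mathcal M$. The limiting solution maps form an adapted flow which preserves order and is nonexpansive in the supremum norm. If $h_0\in C^{2-\gamma}$ and $t\le1$, then $\|\operatorname{osc}(h^\varepsilon_t-h_t)\|_{L^2(\Omega)}=O(\varepsilon^{\eta_1})$.*

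2. *Uniformly in $\varepsilon$ and $t\in[1,2]$,*
$$\|h^\varepsilon_t(x)-h^\varepsilon_t(y)\|_{L^2(\Omega)}\le C(1+\operatorname{osc}h_0)^N|x-y|^{2-\gamma}.$$

3. *The centered solutions with $h_0=0$ on tori of side $L$ converge, as $L\to\infty$ and then $\varepsilon\to0$, to a field $\mathfrak h$ on $\mathbb R^d$. For every $K>0$, the field $K^{2-\gamma}\mathfrak h(K^{-\gamma}t,x/K)$ has the law of $\mathfrak h$. For $t>0$, the law of $\mathfrak h(t,x)$ is not Gaussian.*

*Proof.* Theorem 3.1 verifies the hypothesis of Section 2 at every scale. Part 2 is then (2.7). Parts 1 and 3 are Propositions 3.7 and 3.8. ∎

For $d=1$, differentiation gives a global solution of (1.2) which is a measurable function of the noise. We make no claim about large $\lambda$ or about $\gamma\le4/3$. The solution is identified as the common limit of the approximations (1.4), and we give no separate intrinsic characterization.

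## 2. Solution operators and a priori estimates

### 2.1. The mollified flow

We allow any period $L\ge1$ and regard periodic fields as fields on $\mathbb R^d$. All estimates are uniform in $L$ and in $\lambda\in[0,1]$. Write $B_R(x)$ for balls, $B_R=B_R(0)$, $B(x)=B_1(x)$, $B=B_1(0)$ and $\langle x\rangle=(1+|x|^2)^{1/2}$.

Choose a radial $\rho\in C_c^\infty(B)$ with $\int\rho=0$ and $\int_0^\infty r^{2\alpha-1}|\hat\rho(rk)|^2dr=|k|^{-2\alpha}$. Let $\mathsf W(t,z,r)$ be white noise on $\mathbb R\times\mathbb T_L^d\times(0,\infty)$, with time filtration $\mathcal F_t$. Then
$$\zeta(t)=\int_0^\infty r^{\alpha-1/2}\rho_r*\mathsf W(t,\cdot,r)\,dr$$
has the law of $\Lambda^{-\alpha}\xi$. A *noise of level $\varepsilon$* is a field $\lambda\varphi^t_\varepsilon*\zeta(t)$, where $t\mapsto\varphi^t\in\mathcal M$ is deterministic and piecewise constant. Its $j$-th spatial derivatives have variance at most $C\lambda^2\varepsilon^{-a-2j}$ per unit time. For the part $r>R$ of $\zeta$, the corresponding bound is $CR^{-a-2j}$.

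Let $T_{s,t}\phi$ be the solution at time $t$ driven by such a noise, started from $\phi$ at time $s$, without counterterm. Put
$$c_{s,t}=\mathbb E(T_{s,t}0)(0).\tag{2.1}$$
Write $\bar T_t$ for the flow with $\lambda=0$, and $P^0_t=e^{-t\Lambda^\gamma}$. Inputs are Lipschitz functions on $\mathbb R^d$, but their Lipschitz constants enter estimates only when displayed. We use four standard properties; see Appendix A.

* **Comparison.** The maps $T_{s,t}$ form a flow. They preserve order, commute with constants, and are convex in the input and in the noise.

* **Linearization.** They are smooth in the input. Along a solution $h$, the derivative is the propagator $P_{t,s}$ of $\mathcal L=\partial_t+\Lambda^\gamma-\nabla h\cdot\nabla$. This is the transition kernel of a stable process $Y$ with drift $\nabla h$, run backwards from $(t,x)$ under a law $\mathbf P^{t,x}$. By convexity,
$$P_{t,s}g\le\tau^{-1}\big(T_{s,t}(h_s+\tau g)-T_{s,t}h_s\big),\qquad\tau>0.\tag{2.2}$$

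* **Invariance.** Disjoint time intervals give independent maps with translation-invariant laws. For affine $\ell$, the field $T_{s,t}\ell-\ell-\frac12(t-s)|\nabla\ell|^2$ has the law of $T_{s,t}0$.

* **Zoom.** Let $\mathcal Z_K\phi=K^\chi\phi(\cdot/K)$. Conjugating by $\mathcal Z_K$ and multiplying time by $K^\gamma$ changes $(\varepsilon,L)$ into $(K\varepsilon,KL)$ and leaves $\lambda$ unchanged.

**Exponents.** Fix
$$\nu=\tfrac{3\gamma}2-1\in(1,\gamma),\qquad 2\gamma-2<b<b_1<\nu,\qquad\theta=\tfrac{\gamma-1}2,$$
and an integer $k_0\ge4$ with $b_1(1-1/k_0)>b$. The letter $N$ denotes exponents that depend only on $d,\gamma$ and may change from line to line. Fix $\mu>0$ so small that the finitely many products $N\mu$ below are negligible against the fixed margins. Put $\sigma=\chi-\mu$. Then fix $p$ large in terms of $d,\gamma,\mu$.

**Norms.** Set
$$|f|_x=\sup_y\frac{|f(y)-f(x)|}{\langle y-x\rangle},\qquad\|f\|_x=|f|_x+[f]_{C^\sigma(B(x))},$$
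$$\|f\|=\sup_x\|f\|_x,\qquad\|f\|_w=\sup_x\langle x\rangle^{-\mu}\|f\|_x.$$
Let $\pi_R$ be the projection onto $\overline{B_R}$. *Truncation* means replacing $f$ by $f\circ\pi_R$. It satisfies $\|f\circ\pi_R\|_x\le\|f\|_{\pi_Rx}$.

**Hypothesis.** We say that $\mathrm H(\varepsilon)$ holds if, for every noise of level $\varepsilon$, all $t\le1$ and all $\psi$ with $\operatorname{Lip}\psi\le1$,
$$\Big\|\sup_B|T_{0,t}\psi-\bar T_t\psi-c_{0,t}|\Big\|_{L^p}\le\delta.$$

*In this section, $\mathrm H(\varepsilon')$ is assumed for all $\varepsilon'\ge2\varepsilon_0$, the noise has level $\varepsilon\ge\varepsilon_0$, times lie in $[0,8]$, and $A\ge1$.* The results apply in particular to $\bar T$.

We write $Z\preceq A$ if $\|Z\|_{L^q}\lesssim A$ for every $q<\infty$. For a field $F$, this means $\sup_{B(x)}|F|\preceq A$ uniformly in $x$. The letter $\kappa$ denotes an arbitrarily small positive exponent. Each assertion holds for given $q,\kappa$ provided $\delta$ is small enough, with constants independent of $\delta$ and $\varepsilon_0$. Only finitely many pairs $(q,\kappa)$ are used in the end. Estimates for deterministic inputs extend to $\mathcal F_s$-measurable inputs by conditioning.

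### 2.2. Barrier and displacement estimates

**Lemma 2.1 (Barriers).** *If $\operatorname{Lip}\psi\le A$, then $\sup_{t\le8}|T_{0,t}\psi-\psi-c_{0,t}|\preceq A^{2+\kappa}$.*

*Proof.* Fix $t$ and let $F=\sup_B|T_{0,t}\psi-\psi-c_{0,t}|$. Suppose that $\|F\|_{L^{p_1}}\lesssim1$ whenever $A=1$, $t\le1$ and the level is at least $2\varepsilon_0$. By hypothesis, this holds for $p_1=p$.

Take $K\ge2$ with $K^{\gamma-1}\ge A+1$. Cut $[0,t]$ into $n=\lceil8K^\gamma\rceil$ equal intervals, with maps $T_j$ and constants $c_j$. Put $\psi_j^\pm=\psi\pm\frac jn\langle\cdot\rangle$ and
$$Z_j=\max_\pm\sup_x\Big(|T_j\psi_j^\pm-\psi_j^\pm-c_j|(x)-\frac{\langle x\rangle}n\Big)_+.$$
These variables are independent. Comparison gives
$$\sup_B\Big|T_{0,t}\psi-\psi-\sum c_j\Big|\le2+\sum Z_j.$$
After zooming by $K$, the barriers have slope at most one. A union bound over cubes of side $1/K$ yields
$$\mathbb P(K^\chi Z_j>z)\lesssim K^{3d}z^{d-p_1},\qquad z\ge1.$$
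The case $\psi=0$ shows that $|c_{0,t}-\sum c_j|\lesssim K^{2\gamma-2+6d/p_1}$. Hence $\|F\|_{L^{p_1/2}}$ obeys the same bound.

For $A=1$ and large $\Theta$, choose $K=\Theta^{1/8}$. Apply Lemma A.1 to $K^\chi Z_j$ with $z=\Theta^{1/2}$ and $z'=K^\chi\Theta$. Since $p$ is large,
$$\mathbb P(F>C\Theta)\lesssim K^{3d+2}(K^\chi\Theta)^{d-p_1}+\big(K^{3d+2}\Theta^{(d-p_1)/2}\big)^4\lesssim\Theta^{-p_1-2}.$$
Thus $p_1$ improves to $p_1+1$, and by iteration it is arbitrary. Choosing $K^{\gamma-1}\asymp A$ proves the lemma at a fixed time.

For the supremum, write a dyadic time as a concatenation of dyadic intervals of decreasing lengths. On intervals of length $r^\gamma$, the zoomed estimate gives an error $\preceq r^{\chi-\kappa}A^{2+\kappa}$, even after maximizing over all such intervals. Repeat the barrier argument, adding the slack $r^{\chi/2}\langle\cdot\rangle$ at each length. Both the slacks and the errors are summable. ∎

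**Lemma 2.2 (Displacement).** *If $|\phi|_0\le A$, there is $W\preceq A^N$ such that, along the solution from $\phi$ and for all $t\le8$,*
$$P_{t,0}\langle\cdot\rangle\le W\langle\cdot\rangle,\qquad\sup_{x\in B}\mathbf P^{t,x}\Big(\sup_s|Y_s|>R\Big)\le WR^{-\gamma}\quad(R\ge1).\tag{2.3}$$

*Proof.* Let $R$ be dyadic, let $z$ be a lattice point with $|z|\lesssim R$, and put $A'=A\sqrt R$. By (2.2) and comparison,
$$A'P_{t,0}|\cdot-z|\le CAR+T_{0,t}(2A'|\cdot-z|)-T_{0,t}(-A'|\cdot-z|).$$
Lemma 2.1 and a union bound give $W_1\preceq A^2$ such that
$$\mathbf E^{t,x}|Y_0-x|\le W_1R^{2/3}\qquad\text{for all }t\le8,\ R\ge1,\ |x|\le R.$$
This proves the first bound.

To leave $B_R$ without a jump longer than $R/20$, the process must make six successive displacements of size $R/20$ inside $B_R$. Apply the strong Markov property at the end of one displacement and use the last display twice. This bounds its probability by $80W_1R^{-1/3}$. Six displacements therefore have probability at most $CW_1^6R^{-2}$. A long jump has probability at most $CR^{-\gamma}$. ∎

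For $\mathcal F_s$-measurable inputs, $T_{s,t}\phi'-T_{s,t}\phi=P(\phi'-\phi)$, where $P=\int_0^1DT_{s,t}(\phi+\tau(\phi'-\phi))\,d\tau$ is a Markov kernel. If $|\phi|_0,|\phi'|_0\preceq A$, then (2.3) and Jensen's inequality give $W\preceq A^N$ with
$$\sup_B|PF|\le W^\omega\sup_y\langle y\rangle^{-\omega}|F(y)|,\qquad0<\omega\le\nu.\tag{2.4}$$
In particular, an error $\preceq e$ made at an intermediate time *propagates* to an error $\preceq A^\kappa e$ at the final time.

Large data follow the Hopf–Lax semigroup $Q_t\phi(x)=\sup_y(\phi(y)-|x-y|^2/2t)$.

**Lemma 2.3 (Large data).** *There is $\beta_0>0$ such that $|\phi(x)-\phi(y)|\le A(A+|x-y|)$ implies*
$$T_{0,1}\phi-Q_1\phi-c_{0,1}\preceq A^{2-\beta_0}.$$

*Proof.* Fix a sign. For the upper sign, the functions below are smooth.

First let $\operatorname{Lip}\psi\le A$ and $\pm\nabla^2\psi\le A^{-N_1}$. Let $z$ be a maximizer for $Q_1\psi(0)$, and let $\ell$ be the tangent plane of $\psi$ at $z$. Then $|z|\le A$, $Q_1\ell(0)=Q_1\psi(0)$, and
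$$\pm(\psi-\ell)(y)\le\min\{A^{-N_1}|y-z|^2,\,2A|y-z|\}\lesssim A^{3-N_1(\nu-1)}\langle y\rangle^\nu.$$
For large $N_1$, (2.4) lets us replace $\psi$ by $\ell$ at a cost $\preceq1$. Galilean invariance and Lemma 2.1 then give
$$(T_{0,1}\psi-Q_1\psi-c_{0,1})_\pm\preceq A.$$

Next let $(\psi_t)_{t\le1}$ satisfy $\operatorname{Lip}\psi_t\le A$, $\pm\nabla^2\psi_t\le A$ and $\pm(Q_u\psi_t-\psi_{t+u})\le0$. Put $\beta_1=1/(N_1+2)$ and zoom with $K^{\gamma-1}\asymp A^{1-\beta_1}$. The slope becomes $A^{\beta_1}$ and the one-sided curvature at most $A^{-N_1\beta_1}$. Propagating the $K^\gamma$ errors from the first step gives
$$(T_{0,1}\psi_0-\psi_1-c_{0,1})_\pm\preceq K^{2\gamma-2}A^{\beta_1+\kappa}\asymp A^{2-\beta_1+\kappa}.$$
Here and below, the sum of the intermediate constants is compared with $c_{0,1}$ by applying the same argument to zero data.

Finally, for $t\le2$ we have $\operatorname{Lip}Q_t\phi\lesssim A/\sqrt t$ and $\nabla^2Q_t\phi\ge-1/t$. For the lower bound, use $\psi_t=Q_t\phi$ on each dyadic interval $[r^\gamma,2r^\gamma]$. The propagated errors are $\preceq r^\chi(Ar^{-\chi/2})^{2-\beta_1}(A/r)^\kappa$, which is summable.

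For the upper bound, take $\tau=A^{-\beta_1/4}$. Mollify $Q_{t+\tau}\phi$ in space at scale $A\tau$ and add $CA^2\sqrt\tau$. The resulting family starts above $\phi$, ends within $CA^2\sqrt\tau$ of $Q_1\phi$, and has slope $\lesssim A^{1+\beta_1/8}$. It satisfies $Q_u\psi_t\le\psi_{t+u}$ by Jensen's inequality. This gives $\beta_0=\beta_1/8$. ∎

**Lemma 2.4 (Bounded data).** *For fixed $A,R,q$,*
$$\Big\|\sup_{B_R}|T_{0,t}\phi-\bar T_t\phi-c_{0,t}|\Big\|_{L^q}\to0\qquad(\delta\to0),$$
*uniformly over $|\phi|_0\le A$, $t\le8$ and the noise.*

*Proof.* If $\operatorname{Lip}\phi$ is bounded, cut $[0,t]$ into a bounded number of intervals on which the hypothesis applies after zooming. Lemma 2.1 upgrades smallness in $L^p$ to higher moments, and (2.4) propagates the errors.

In general, (2.4) with $\omega=\nu$ allows us to truncate $\phi$. Lemma 2.3, zoomed, then shows that both flows at a small time $\tau$ are within $O(\tau^c)$ of $Q_\tau\phi$, for some $c>0$. Since $Q_\tau\phi$ has a bounded Lipschitz constant, the first case applies from time $\tau$ on. ∎

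### 2.3. Regularity at all scales

Let $\mathsf s(\phi)$ be the least $A\ge0$ such that $|\phi(x)-c|\le A(1+A+|x|)$ for some constant $c$. In this subsection, $C_0\ge1$ depends only on $d,\gamma$.

**Lemma 2.5 (One step for the solution).** *Let $K\ge K_0(d,\gamma)$, $\iota\in(0,1)$ and $q<\infty$. If $\delta$ is small enough, then for all $\phi$ and $t\in[\frac12,1]$,*
$$\|\mathsf s(\mathcal Z_KT_{0,t}\phi)\|_{L^q}\le K^{-\theta}\max\{\mathsf s(\phi),\iota\}.$$

*Proof.* Let $A=\max\{\mathsf s(\phi),\iota\}$ and take $c=0$. It suffices to find a constant $c'$ such that
$$|T_{0,t}\phi(x)-c'|\le C_0A|x|+\mathcal EA(1+A+|x|),\tag{2.5}$$
with $\|\mathcal E\|_{L^q}$ as small as we please. Indeed, this gives
$$\mathsf s(\mathcal Z_KT_{0,t}\phi)\le A\big((C_0+\mathcal E)K^{1-\gamma}+K^\chi\mathcal E+(K^\chi\mathcal E)^{1/2}\big).$$

For large $A$, compare with
$$\phi^+=\max\{\phi,\,2A|x|-CA^2\},\qquad\phi^-=\min\{\phi,\,CA^2-2A|x|\}.$$
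For large $C$, the functions $Q_t\phi^\pm$ agree at the origin and have slope $\lesssim A$. Lemma 2.3 gives (2.5) with $\mathcal E\preceq A^{-\beta_0/2}$.

For bounded $A$, put $\bar h_t=\bar T_t\phi$, with propagator $\bar P$. We have $\nabla\bar h_t=\bar P_{t,s}\nabla\bar h_s$ and $\bar{\mathcal L}\bar h=-\frac12|\nabla\bar h|^2$. Together with (2.2) and comparison with cones, this gives
$$t|\nabla\bar h_t|^2\le2(\bar P_{t,0}\phi-\bar h_t)\le2(\bar T_t(2\phi)-2\bar T_t\phi)\le CA(1+A+|x|).$$
For $A\ge1$, we obtain $|\nabla\bar h_t|\le CA$ on $B_{1+A}$. For $A\le1$, the same bound follows by inserting the display into Duhamel's formula from time $1/4$. Outside $B_{1+A}$, use comparison with cones. Altogether $|\bar h_t(x)-\bar h_t(0)|\le C_0A|x|$.

Now (2.5) follows from Lemma 2.4 on a large ball, and from Lemma 2.1 for cones outside it. ∎

**Lemma 2.6 (One step for the linearization).** *Fix $K\ge1$ and $t\in[\frac12,1]$. As $\delta\to0$ and $\mathsf s(\phi)\to0$, the probability that*
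$$|K(P_{t,0}g)(\cdot/K)|_0\le C_0|g|_0\quad\text{for all }g$$
*tends to one.*

*Proof.* Limits are in probability, and inequalities hold with probability tending to one. Comparison with cones and Lemma 2.4 give $|h_s|_0\to0$ for each $s$. For Lipschitz $g$, we have $\bar T_u(\tau g)=\tau P^0_ug+O(\tau^2)$. Thus (2.2) for $\pm g$, (2.4) and Lemma 2.4 imply
$$P_{u,s}g\to P^0_{u-s}g\quad\text{locally uniformly, for all fixed }s<u.\tag{2.6}$$
Also, (2.2) with $\tau=1$ gives $P_{u,0}\langle\cdot\rangle\le C\langle\cdot\rangle$.

We next prove equicontinuity. Let $0\le v\le1$ solve $\mathcal Lv=0$. Let $P'$ be the kernel of $Y$ killed at its first jump longer than one, and let $k$ be the intensity of these jumps. Then
$$v_u\ge\int_{u-\tau}^uP'_{u,s}(k*v_s)\,ds.$$
Fix $\tau=\tau(d,\gamma)$ small. By (2.6), the set $S$ of $s\in[u-\tau,u]$ with $\inf_BP'_{u,s}(\cdot,B_2)\ge\frac12$ has measure at least $\tau/2$. Hence $\inf_Bv_u\ge c\int_S\int_{B_5\setminus B_4}v_s$. Adding the same inequality for $1-v$ gives $\operatorname{osc}_Bv_u\le1-c_1$, with $c_1=c_1(d,\gamma)>0$.

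Splitting the data into its parts inside and outside $B_R$, and using (2.6) again, yields
$$\operatorname{osc}_Bv_u\le(1-c_1)\operatorname{osc}_{B_R}v_{u-\tau}+C/R.$$
This holds at every fixed center and scale. Iterate it over the radii $R^{-1},\dots,R^{-J}$, using consecutive time intervals ending at $1/4$. For large $R$ and $J$, the oscillation of $v_{1/4}$ on balls of radius $R^{-J}$ is arbitrarily small.

By (2.6) for $(|\cdot|-R)_+$, the tails of $g$ are negligible. Thus, on any fixed ball, the functions $P_{1/4,0}g$ with $|g|\le\langle\cdot\rangle$ are approximated to any prescribed accuracy by a fixed finite set of Lipschitz functions. Applying (2.6) to this set gives
$$\sup_{|g|\le\langle\cdot\rangle}\ \sup_B|P_{t,0}g-P^0_{t-1/4}P_{1/4,0}g|\to0.$$
The second function has gradient at most $C$ on $B$. Outside $B$, use $P_{t,0}\langle\cdot\rangle\le C\langle\cdot\rangle$. ∎

**Proposition 2.7 (Regularity).** *For $|\phi|_0\le A$, $t\in[\frac12,8]$ and $r\le1$,*
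$$|\mathcal Z_{1/r}T_{0,t}\phi|_0\preceq1+A^Nr^\theta,\tag{2.7}$$
$$\sup_{|g|_0\le1}\ \sup_x\frac{|P_{t,0}g(x)-P_{t,0}g(0)|}{r+|x|}\preceq A^Nr^{-\kappa}.\tag{2.8}$$

*Proof.* By Lemmas 2.1 and 2.2 and a bounded zoom, we may take $t=1$. Choose $K\ge\max\{K_0,4,(2C_0)^{1/\kappa}\}$. It suffices to treat $r=K^{-n}$. Put $t_k=1-K^{-k\gamma}$ for $k<n$, $t_n=1$, and $\phi_k=\mathcal Z_{K^k}h_{t_k}$. Lemma 2.5, applied conditionally, gives
$$\|\mathsf s(\phi_k)\|_{L^q}\lesssim K^{-\theta k}A+\iota.$$
Since $|\phi|_0\lesssim\mathsf s(\phi)(1+\mathsf s(\phi))$, this proves (2.7).

For (2.8), measure $v=P_{\cdot,0}g$ at step $k$ by $|K^kv_{t_k}(\cdot/K^k)|_0$. Divide the steps into cycles. A cycle ends at the next index with $\mathsf s(\phi_k)\le\iota$, or at $n$. For a cycle starting at $k$, Lemma 2.5 bounds its length $D$ by
$$\mathbb P(D>j\mid\mathcal F_{t_k})\le\big(K^{-\theta j}\max\{\mathsf s(\phi_k)/\iota,1\}\big)^{q'},$$
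with $q'$ as large as we wish. By Lemma 2.2, the operator norm $\Gamma$ over the cycle is at most $2K^DW$, where $W$ has conditional moments $\lesssim(1+\mathsf s(\phi_k))^N$.

For the first cycle, this gives $\Gamma\preceq A^N$, with $N$ independent of $K$. Every later cycle starts with $\mathsf s(\phi_k)\le\iota$. Choose $q'$ so that the contribution of $D\ge2$ to $\mathbb E[\Gamma^q\mid\mathcal F_{t_k}]$ is small. Then choose $\iota$ and $\delta$ by Lemma 2.6. We obtain
$$\mathbb E[\Gamma^q\mid\mathcal F_{t_k}]\le(2C_0)^q.$$
There are at most $n$ cycles, and $(2C_0)^n\le r^{-\kappa}$. ∎

Apply these bounds at other centers and use Kolmogorov's criterion. If $\sup_x|\phi|_x\le A$ and $t\ge\frac12$, then uniformly in $x$,
$$\|\mathcal Z_KT_{0,t}\phi\|_x\preceq1+A^NK^{-\theta},\qquad\|\mathcal Z_KP_{t,0}g\|_x\preceq A^NK^{1-\gamma+\kappa}\sup_y|g|_y.\tag{2.9}$$
The first bound also holds with any Hölder exponent below $\chi$. Likewise, $P_{t,0}$ maps $\{|g|\le\langle\cdot\rangle\}$ into $C^{3/4}(B)$ with norm $\preceq A^N$.

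If $\|\phi\|_w\le A$, then $|\mathcal Z_{1/r}\phi|_0\lesssim Ar^{-\mu}$. Consequently,
$$|\mathcal Z_{1/r}T_{0,t}\phi|_0\preceq(Ar^{-\mu})^N\qquad\text{for all }t\le8,\ r\le1.\tag{2.10}$$
To see this, use Lemma 2.1 when $t\le r^\gamma$, and (2.7) at scale $\min\{t,1\}^{1/\gamma}$ otherwise.

### 2.4. Derivative and locality estimates

**Lemma 2.8 (Derivatives with a small loss).** *Let $\|\phi\|_w\le A$, $\|g\|_w\le1$, $g(0)=0$, $t\ge\frac12$ and $\bar\varepsilon=\min\{\varepsilon,1\}$. For $1\le k\le k_0+1$,*
$$\|D^kT_{0,t}(\phi)g^{\otimes k}\|_{C^{3/4}(B)}\preceq\bar\varepsilon^{-\kappa}A^N.$$

*Proof.* Let $X$ solve the linear equation with the same noise and zero data. Its first two derivatives are $\preceq\bar\varepsilon^{-N}$, uniformly in time. The function $w=h-X$ satisfies
$$\mathcal Lw\le-\tfrac14|\nabla h|^2+|\nabla X|^2,\qquad w_t\ge P^0_t\phi,\qquad\mathcal L(t\nabla w)=\nabla w+t\nabla^2X\,\nabla h.$$
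The first two relations and Lemma 2.2 give
$$\sup_t\sup_B\int_0^tP_{t,s}|\nabla h_s|^2ds\preceq(A/\bar\varepsilon)^N.\tag{2.11}$$
The third, applied at all centers, gives $t|\nabla h_t(x)|\le W_1\langle x\rangle^{N\mu}$ with $W_1\preceq(A/\bar\varepsilon)^N$.

Fix any $s<t$, and put $u=t-s$ and $s'=s+u/2$. Let $v=P_{\cdot,s}f$ with $|f|\le\langle\cdot\rangle$, so that $|v|\le W\langle\cdot\rangle$. Duhamel's formula reads
$$\nabla v_{t'}=\nabla P^0_\tau v_{t'-\tau}+\int_0^\tau\nabla P^0_{\tau'}(\nabla h\cdot\nabla v)_{t'-\tau'}\,d\tau'.$$
Let $G=\sup_{t'>s',\,x}(t'-s')^{1/\gamma}\langle x\rangle^{-\nu}|\nabla v_{t'}(x)|$, and choose
$$\tau=\min\Big\{\tfrac12(t'-s'),\ \big(CW_1\langle x\rangle^{N\mu}/u\big)^{-\gamma/(\gamma-1)}\Big\}.$$
The integral then contributes at most $G/2$. Hence $G\preceq(A/\bar\varepsilon u)^N$.

Use the formula again at $t'=t$, with $\tau$ a large fixed power of $\bar\varepsilon u/16A$. The integral is now $\preceq1$ on $B$. Bound the first term by (2.8), zoomed to scale $\min\{u,1\}^{1/\gamma}$, using (2.10) and a net of mesh $\tau^{1/\gamma}$. The only loss in $\tau$ is $\tau^{-\kappa}$. Thus
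$$|\nabla P_{t,s}f(x)|\le G_{t,s}\langle x\rangle^{N\mu}\sup_y\frac{|f(y)-f(x)|}{u^{1/\gamma}+|y-x|},\qquad G_{t,s}\preceq\bar\varepsilon^{-\kappa}(Au^{-\mu})^N.\tag{2.12}$$

The derivatives $v_k=D^kT_{0,\cdot}(\phi)g^{\otimes k}$ satisfy $v_1=P_{\cdot,0}g$ and, for $k\ge2$,
$$\mathcal Lv_k=\frac12\sum_{0<i<k}\binom ki\nabla v_i\cdot\nabla v_{k-i},\qquad v_k(0)=0.$$
By (2.12) and induction on $k$,
$$\sup_x\langle x\rangle^{-N\mu}|\nabla v_k(t,x)|\preceq\bar\varepsilon^{-\kappa}A^Nt^{1/\gamma-1-N\mu}.$$
The inductive step uses $\int_0^t(t-s)^{-1/\gamma-N\mu}s^{2/\gamma-2-N\mu}ds$, which converges because $1<\gamma<2$. Lemma 2.2 then bounds $v_k$ itself. ∎

An *$R$-copy* of $\mathsf W$ is obtained by independently resampling $\mathsf W$ on $\mathbb R\times D$, where $D$ is any Borel set disjoint from $\{|z|\le R,\ r\le R\}$. Here $|z|$ is distance on the torus. Tildes denote objects built from the copy.

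**Lemma 2.9 (Locality).** *Let $\varepsilon\le1$, $R\ge16$ and $t\ge\frac12$. Suppose $\phi=\tilde\phi$ on $B_R$ and $\|\phi\|_w,\|\tilde\phi\|_w\le A$. For an $R$-copy,*
$$\sup_B|T_{0,t}\phi-\tilde T_{0,t}\tilde\phi-Z|\preceq A^NR^{-b_1}.$$
*The real random variable $Z$ does not depend on the mollifier, and it depends on the inputs only through $g=\phi-\tilde\phi$.*

*Proof.* First change the input and resample only the part $r\le R/4$. The noises then agree on $B_{R/2}$, where $w=h-\tilde h$ satisfies $\mathcal Lw=-\frac12|\nabla w|^2\le0$. Lemma 2.1 for cones gives $|w_s(y)-g(y)|\le W\langle y\rangle^{3\mu}$ for all $s,y$, with $W\preceq A^N$.

Let $\omega$ be a cutoff equal to one on $B_{R/2}$ and supported in $B_R$. Let $k_\gamma$ be the jump kernel. On $B_{R/4}$,
$$\mathcal L(\omega w)\le k_\gamma*((1-\omega)w)=f_0+O(WR^{3\mu-\gamma}),\qquad f_0=k_\gamma*g.$$
There, $|f_0|\lesssim AR^{1-\gamma}$ and $|\nabla f_0|\lesssim AR^{-\gamma}$. Apply Dynkin's formula up to the exit from $B_{R/4}$ and use (2.3). This gives
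$$\sup_B(w_t-tf_0(0))_+\preceq A^NR^{3\mu-\gamma}.$$
Exchanging the two solutions gives the lower bound.

On the remaining part of $D$, interpolate by $\mathsf W_\vartheta=\cos\vartheta\,\mathsf W+\sin\vartheta\,\tilde{\mathsf W}$. The field $\dot\zeta$ generated by $\partial_\vartheta\mathsf W_\vartheta$ is independent of the interpolated noise. Therefore
$$\partial_\vartheta h_t(x)-\lambda\int_0^t\dot\zeta(s,0)\,ds=\lambda\int_0^t\big[P_{t,s}(\varphi^s_\varepsilon*\dot\zeta(s))(x)-\dot\zeta(s,0)\big]ds$$
is conditionally Gaussian. By (2.3), its conditional standard deviation is $\preceq A^NR^{-1-a/2}=A^NR^{-\nu}$ for $x\in B$. Integrate in $\vartheta$. The supremum over $B$ follows from a net of polynomial size in $R$ and the Hölder bound (2.7), at a cost $R^\kappa$. ∎

## 3. Renormalization

### 3.1. The induction and the block decomposition

A *pair of level $\varepsilon$* consists of a time $t\in[2,8]$ and two noises of level $\varepsilon$, built from the same $\mathsf W$, whose mollifiers agree outside $[1,t-1]$. Define
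$$E(\phi)=T'_{0,t}\phi-T_{0,t}\phi-(c'_{0,t}-c_{0,t}).$$
Galilean invariance gives
$$\mathbb E\,E(\ell)=0\qquad\text{for every affine }\ell.\tag{3.1}$$
Put $\mathcal X=L^p(\Omega;C^\sigma(B))$, $\mathcal Y=L^p(\Omega;C(B))$, $\Delta_gE(\phi)=E(\phi+g)-E(\phi)$ and
$$\eta=\tfrac1{40}\min\{\chi,\ b-2\gamma+2,\ d-a\}.$$

**Theorem 3.1 (Irrelevance of the mollifier).** *There are $m,M\ge1$ with the following property. For every sufficiently small $\delta$, there is $\lambda_0>0$ such that for $\lambda\le\lambda_0$, $\mathrm H(\varepsilon)$ holds for all $\varepsilon>0$, and every pair of level $\varepsilon\le1$ satisfies*
$$\|E(\phi)\|_{\mathcal X}\le\varepsilon^\eta A^m,\tag{I}$$
$$\|\Delta_g^3E(\phi)\|_{\mathcal X}\le M\varepsilon^\eta A^m\|g\|^{5/2},\tag{II}$$
$$\|E(\phi)-\tilde E(\tilde\phi)\|_{\mathcal Y}\le M\varepsilon^\eta A^mR^{-b}.\tag{III}$$
*Here $A,R\ge1$, $\|\phi\|,\|\tilde\phi\|\le A$, $\|g\|\le1$, $\phi=\tilde\phi$ on $B_R$, and $\tilde E$ is built from an $R$-copy.*

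Until the end of Section 3.4, assume the conclusions at all levels $\ge2\varepsilon_0$, and let $\varepsilon_0\le\varepsilon\le1$. Section 2 then applies. Implicit constants may depend on $m$, but not on $M$.

Let $4\le K\le1/\varepsilon$ and $t_j=1+jK^{-\gamma}<t-1$. Change the mollifier successively on the intervals $[t_j,t_{j+1}]$. Put $s_j=t_j-2K^{-\gamma}$ and $u_j=t_j+2K^{-\gamma}$. After zooming, the $j$-th change on $[s_j,u_j]$ is a pair $E_j$ of level $K\varepsilon$ on $[0,4]$, with mollifiers that agree outside $[2,3]$. Telescoping gives
$$E(\phi)=\sum_jP_jF_j-e_K,\qquad F_j=\mathcal Z_K^{-1}E_j(\phi_j),\qquad\phi_j=\mathcal Z_KT'_{0,s_j}\phi.\tag{3.2}$$
Here $P_j=\int_0^1DS_j(\psi_j^\tau)\,d\tau$, where $S_j=T_{u_j,t}$ and $\psi_j^\tau$ interpolates linearly between the two states at time $u_j$. The constant $e_K$ is the mean of the sum at $\phi=0$. There are at most $8K^\gamma$ terms, and $s_j,\ t-u_j\ge\frac12$. By Section 2, there are $W_j\preceq A^N$ with
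$$\|P_jF\|_{C^{3/4}(B)}\le W_j\sup_y\frac{|F(y)|}{\langle y\rangle},\qquad\|P_jF\|_{C(B)}\le W_j\sup_y\frac{|F(y)|}{\langle y\rangle^\nu}.\tag{3.3}$$

### 3.2. Consequences of the induction hypothesis

**Lemma 3.2 (Arbitrary changes of mollifier).** *There are $\eta_1,m_1>0$ such that, for any two noises of level $\varepsilon$ built from $\mathsf W$, all $t\le8$ and $\|\phi\|_w\le A$,*
$$\Big\|\sup_B|T'_{0,t}\phi-T_{0,t}\phi-c'_{0,t}+c_{0,t}|\Big\|_{L^2}\lesssim\varepsilon^{\eta_1}A^{m_1}.$$

*Proof.* By Lemma 2.1, we may take $\varepsilon$ small. Suppose first that $\|\phi\|\le A$, and let $K$ be a small power of $1/\varepsilon$. Change the mollifier on $[0,3K^{-\gamma}]$, then on consecutive intervals of length $K^{-\gamma}$, and finally on an interval of length between $K^{-\gamma}$ and $2K^{-\gamma}$. If $t\le5K^{-\gamma}$, use a single interval.

By Lemma 2.1 and (2.10), the first and last changes cause errors $\preceq K^{\kappa-\chi}(AK^\mu)^N$.

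Each other change has the form $E_j(\phi_j)$, with $\|\phi_j\|_x\preceq(AK)^N$. Truncate $\phi_j$ at radius $1/\varepsilon$ about the point of evaluation. By (2.4), this costs $(AK)^N\varepsilon^{\nu-1}$. By (I), the truncated term is $\lesssim(K\varepsilon)^\eta(AK)^{Nm}\varepsilon^{-\kappa}$ in $\mathcal Y$.

Propagate these errors by (2.4) with $\omega=1$. If the power defining $K$ is small enough, their sum is bounded as claimed. For $\|\phi\|_w\le A$, first truncate $\phi$ at a small power of $1/\varepsilon$. ∎

Enlarge $\mathcal M$ so that it contains $\varphi^0_u$, $u\in[\frac12,1]$, for one mollifier $\varphi^0$. Every noise of level $\varepsilon$ is then linked to the noise with mollifier $\varphi^0_1$ by changes covered by Lemma 3.2, with a bounded number in each dyadic range of levels.

**Corollary 3.3 (Derivatives without loss).** *Under the assumptions of Lemma 2.8, for $1\le k\le k_0$,*
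$$\|D^kT_{0,t}(\phi)g^{\otimes k}\|_{C^\sigma(B)}\preceq A^N,\tag{3.4}$$
*with $N$ independent of $m$.*

*Proof.* Consider one link, of level $\varepsilon'$. Let $f(\tau)$ be the centered difference of the two flows at $\phi+\tau g$. Interpolate between Lemma 3.2 and the bound $\|f(\tau)\|_{C^{\chi-\mu/2}(B)}\preceq A^N$, giving the former a very small weight. This yields
$$\|f(\tau)\|_{L^q(C^\sigma(B))}\lesssim\varepsilon'^{\,c}A^{N+1}$$
for some $c=c(q,m)>0$. By Lemma 2.8, $f^{(k_0+1)}\preceq\varepsilon'^{-\kappa}A^N$. For $\kappa\ll c$, inequality (A.1) bounds the intermediate derivatives by a positive power of $\varepsilon'$. Sum over the links. ∎

Call a random input *tame* for a pair if it is independent of the pair's noise and $\|\phi\|_x\preceq1$ uniformly in $x$. Then $\|\phi\circ\pi_R\|\preceq R^\kappa$. For a pair of level $\varepsilon'\in[2\varepsilon_0,1]$, apply (I) and (III) conditionally to successive dyadic truncations. This gives
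$$\mathbb E\Big[\sup_B|E(\phi)|^p\,\Big|\,\phi\Big]^{1/p}\preceq M\varepsilon'^\eta,\qquad\|E(\phi)-E(\phi\circ\pi_R)\|_{\mathcal Y}\lesssim M\varepsilon'^\eta R^{\kappa-b}.\tag{3.5}$$
By (2.9), the inputs $\phi_j$ are tame when $K\ge A^N$.

The next lemma gains integrability. It lets us discard rare events without accumulating losses from Hölder's inequality over the scales.

**Lemma 3.4 (Improved size bound).** *There is $m_0=m_0(d,\gamma)$, independent of $m$, such that for $\|\phi\|\le A$,*
$$\|E(\phi)\|_{L^{p+1}(C^{3/4}(B))}\lesssim M\varepsilon^\eta A^{m_0}.$$

*Proof.* For $\Theta\ge1$, let $K=4A^N\Theta^{1/8}$. Take $N$ so large that the $\phi_j$ are tame and $W_j\preceq K^{\chi/16}$. We show that $\|E(\phi)\|_{C^{3/4}(B)}$ exceeds $CM\varepsilon^\eta A^{m_0}\Theta$ with probability $\lesssim\Theta^{-p-2}$.

If $K\varepsilon>1$, then $\varepsilon^\eta>K^{-\eta}$. The claim follows from $\|E(\phi)\|_{C^{3/4}(B)}\preceq A^N$, which comes from Lemma 2.1 and smoothing on $[t-1,t]$.

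Otherwise use (3.2) and put
$$Z_j=\frac1{M(K\varepsilon)^\eta}\sup_y\frac{|E_j(\phi_j)(y)|}{\langle y/K\rangle}.$$
By (3.5), $U_j=\mathbb E[Z_j^p\mid\mathcal F_{s_j}]\preceq K^d$. Outside an event of probability $\lesssim\Theta^{-p-2}$, we have $U_j\le K^{d+1}$ and $W_j\le K^{\chi/8}$ for all $j$.

Apply Lemma A.1 to $Z_j\mathbf 1_{\{U_j\le K^{d+1}\}}$, with $z=K\Theta^{1/2}$ and $z'=K^{\chi/2}\Theta$. For large $p$, the exceptional probability is
$$\lesssim K^{d+3-p\chi/2}\Theta^{-p}+\big(K^{d+3-p}\Theta^{-p/2}\big)^4\lesssim\Theta^{-p-2}.$$
Off these events, (3.3) bounds the sum in (3.2) by
$$CM\varepsilon^\eta K^{\eta-7\chi/8}\big(K^3\Theta^{1/2}+K^{\chi/2}\Theta\big)\lesssim M\varepsilon^\eta A^{3N}\Theta.$$
Finally, $|e_K|\lesssim M\varepsilon^\eta K^3$. ∎

We record two further consequences for pairs of level $\varepsilon'\in[2\varepsilon_0,1]$. Interpolating (III) with Lemma 3.4, and using $\sigma<2/3$, gives for tame $\phi$
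$$\|E(\phi)\|_{\mathcal X}\lesssim M\varepsilon'^\eta,\qquad\|E(\phi)-E(\phi\circ\pi_R)\|_{\mathcal X}\lesssim M\varepsilon'^\eta R^{-b/10}.\tag{3.6}$$
By (I), (II), (A.2) and polarization, for $\|\phi\|\le A$ and $\|g\|,\|g'\|\le1$,
$$\|DE(\phi)g\|_{\mathcal X}+\|D^2E(\phi)(g,g')\|_{\mathcal X}\lesssim M\varepsilon'^\eta A^m.\tag{3.7}$$

### 3.3. Smoothness and locality

Fix $\beta=\beta(d,\gamma)>0$ so small that all products $N\beta$ below are less than
$$\tfrac14\min\{\eta,\ b_1(1-1/k_0)-b\}.$$
Set $m=m_0+4/\beta^2$.

**Proposition 3.5.** *There is $R_0$, independent of $M$, such that (II) holds at level $\varepsilon$ when $\|g\|\le1/R_0$, and (III) holds when $R\ge R_0$.*

*Proof.* In (II), put $R=1/\|g\|$. In both cases, put $K=R^\beta$. It suffices to prove the desired bound with an additional factor $CK^{-\eta}$.

We make three reductions.

* If $A>R^{\beta^2}$, Lemma 3.4 and the choice of $m$ suffice. So assume $A\le K^\beta$. Then the $\phi_j$ are tame.
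* If $K\varepsilon>1$, use (3.4) for (II). For (III), apply Lemma 2.9 to both flows; the two copies of $Z$ cancel. So assume that (3.2) is available.
* By Lemma 3.4 and Hölder's inequality, we may discard events of probability $\lesssim R^{-4p(p+1)}$. Thus polynomially many variables which are $\preceq A^NR^\kappa$, including the $W_j$, may be assumed to be at most $K^\eta$.

*Proof of (II).* Apply (3.2) to $\phi+ig$ for $i=0,\dots,3$, and let $\Delta$ denote differences in $i$. Write $v_k=\Delta^k\phi_j$, evaluated at $i=0$. By (2.9) and (3.4),
$$\|v_1\|_x\preceq R^{-1}K^{1-\gamma+\eta},\qquad\|v_k\|_x\preceq KR^{-k}\quad(k=2,3).$$
Truncate these inputs at radius $R^{100}$. By (3.6), the error is $\lesssim M(K\varepsilon)^\eta R^{-4}$. The displayed bounds then hold for $\|\cdot\|$, with a loss $R^\kappa$. We have
$$\begin{aligned}\Delta^3[E_j(\phi_j)]={}&\Delta^3_{v_1}E_j(\phi_j)+E_j(\phi_j+3v_1+3v_2+v_3)-E_j(\phi_j+3v_1)\\&-3\big[E_j(\phi_j+2v_1+v_2)-E_j(\phi_j+2v_1)\big].\end{aligned}$$
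The terms $DE_j(\phi_j)v_2$ cancel. Hence (II) at level $K\varepsilon$ and (3.7) give, at every center,
$$\|\Delta^3[E_j(\phi_j)]\|_{\mathcal X}\lesssim M(K\varepsilon)^\eta R^\kappa\big[(R^{-1}K^{1-\gamma+\eta})^{5/2}+K^2R^{-3}\big],$$
$$\|\Delta^k[E_j(\phi_j)]\|_{\mathcal X}\lesssim M(K\varepsilon)^\eta K^2R^{\kappa-k}\qquad(k\le2).$$
On the event $\|v_1\|>1$, use (I) in place of (II).

Expand $\Delta^3(P_jF_j)$ by the discrete Leibniz rule. By (3.3) and $d/p\le\eta$, the terms $P_j\Delta^3F_j$ sum to at most
$$CM\varepsilon^\eta K^{2\gamma-2+3\eta}R^\kappa\big[(R^{-1}K^{1-\gamma+\eta})^{5/2}+K^2R^{-3}\big]\lesssim M\varepsilon^\eta R^{-5/2}K^{-\eta}.$$
The gain comes from $\frac52(\gamma-1)>2\gamma-2$.

For $k\ge1$, condition on $\mathcal F_{u_j}$. The chain rule and (3.4), applied to $S_j$ and to $\psi_j^\tau$, bound the conditional $\mathcal X$-norm of $(\Delta^kP_j)F$ by $R^{-k}W_j'\|F\|_w$. Here $F$ and $W_j'$ are $\mathcal F_{u_j}$-measurable, and $W_j'\preceq A^N$. We may assume $W_j'\le K^\eta$. Since $\mu p>d$, the weighted norm of $\Delta^{3-k}F_j$ is controlled in $L^p$ by the local bounds above. These terms therefore sum to $\lesssim M\varepsilon^\eta K^NR^{\kappa-3}$, which is sufficient.

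*Proof of (III).* By (3.2),
$$E(\phi)-\tilde E(\tilde\phi)=\sum_jP_j(F_j-\tilde F_j)+\sum_j(P_j-\tilde P_j)\tilde F_j.$$

For the first sum, work in zoomed coordinates near a point $y$ with $|y|\le KR/4$. Let $\pi$ be the projection onto the closed ball $B_{KR/4}(y)$. By (3.5) and (III), we may replace the two terms by $E_j(\phi_j\circ\pi)$ and $E_j(\tilde\phi_j\circ\pi)$. The cost is $CM(K\varepsilon)^\eta(KR)^{\kappa-b}$. Lemma 2.9, at centers in $B_{R/2}$, gives
$$\sup_x|(\phi_j-\tilde\phi_j)\circ\pi|_x\preceq KR^{\kappa-b_1}.$$

The mollifiers of $E_j$ agree on $[0,2]$. Thus, up to a constant, $E_j$ is the flow on $[0,1]$ followed by a pair on $[1,4]$. By (2.9), this initial flow produces tame inputs whose difference is $\preceq KR^{\kappa-b_1}$ in $\|\cdot\|_x$. By (3.6) and (3.7), the remaining difference is $\lesssim M(K\varepsilon)^\eta KR^{\kappa-b_1}$.

For $|y|>KR/4$, use the first bound in (3.5). The weight in the second bound of (3.3) supplies a factor $R^{d/p-\nu}\le R^{-b_1}$. Altogether, the first sum is at most
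$$CM\varepsilon^\eta K^{2\gamma-2+3\eta}\big[(KR)^{\kappa-b}+KR^{\kappa-b_1}\big]\lesssim M\varepsilon^\eta R^{-b}K^{-\eta}.$$
Here the gain comes from $b>2\gamma-2$.

For the second sum, condition on both noises up to $u_j$. Write $\psi,\tilde\psi$ for corresponding interpolated states, and put $g=(\psi-\tilde\psi)\circ\pi_{R/2}$. Then $\psi=\tilde\psi+g$ on $B_{R/2}$, and Lemma 2.9 gives $|g|_0\preceq A^NR^{\kappa-b_1}$. For $\|F\|_w\le1$, consider
$$f(\tau)=S_j(\psi+\tau F)-\tilde S_j(\tilde\psi+\tau F),\qquad\tau\in[0,1].$$
By Lemma 2.9 and (2.4), $f$ lies within $W_j'R^{-b_1}$ of a random constant independent of $\tau$, in the conditional $\mathcal Y$-norm. By (3.4), $f^{(k_0)}$ is bounded by $W_j'$. Here $W_j'\preceq A^NR^\kappa$ is measurable with respect to the conditioning.

Inequality (A.1) bounds $f'(0)$ by $CW_j'R^{-b_1(1-1/k_0)}$. After averaging over the interpolated states, the second sum is therefore $\lesssim M\varepsilon^\eta K^NR^{-b_1(1-1/k_0)}$. This is sufficient by the choice of $\beta$. ∎

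Set $M=8\cdot4^mR_0^3$. The remaining cases of (II) and (III) then follow from (I) by the triangle inequality.

### 3.4. Contraction and closure

**Proposition 3.6.** *If $\delta$ is small enough, (I) holds at level $\varepsilon$.*

*Proof.* Since $m>m_0$, Lemma 3.4 proves (I) when $A$ exceeds a constant $A_0$. Assume $A\le A_0$. From now on, constants may depend on $A_0$ and $M$.

By interpolation with Lemma 3.4, it suffices to make $\varepsilon^{-\eta}\|E(\phi)(x)\|_{L^2}$ smaller than a prescribed constant. By translation, take $x=0$. We first choose $K$ large and then $\delta$ small. If $K\varepsilon>1$, Lemma 2.4 suffices. Otherwise it is enough to estimate the sum in (3.2), because the same estimate at $\phi=0$ bounds $e_K$.

*Reduction to deterministic coefficients.* The solution $\bar h=\bar T\phi$ has bounded first and second derivatives for times at least $\frac12$. This follows from the gradient bound in Lemma 2.5 and Duhamel's formula. Let $\bar P_j$ be its propagator from $u_j$ to $t$, and put $\bar\phi_j=\mathcal Z_K\bar h_{s_j}$.

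As in (2.6), convexity and Lemma 2.4 give $(P_j-\bar P_j)F(0)\to0$ as $\delta\to0$, for every fixed Lipschitz $F$. The set $\{\|F\|_w\le1,\ F(0)=0\}$ is precompact for the norm $\sup\langle y\rangle^{-\nu}|F(y)|$. Hence (3.3) gives
$$\Big\|\sup_{\|F\|_w\le1}|(P_j-\bar P_j)F(0)|\Big\|_{L^4}\to0.$$
Lemma 2.4 and interpolation with (2.9) also give $\|\phi_j-\bar\phi_j\|_x\to0$ in high moments, uniformly in $x$. By (3.6) and (3.7), we may therefore replace the sum by
$$\Sigma=K^{-\chi}\sum_j\int\bar P_j(0,dy)\,E_j(\bar\phi_j)(Ky).$$
For fixed $K$, the error is $o(1)\varepsilon^\eta$ as $\delta\to0$.

*The mean.* Let $\|g\|\le1$ and suppose that $g$ vanishes on $B_R$. For bounded $\|\psi\|$, (III) shows that $\tau\mapsto E_j(\psi+\tau g)$ varies by $\lesssim(K\varepsilon)^\eta R^{-b}$ on $[0,1]$. By (3.7) and (A.1),
$$\|DE_j(\psi)g\|_{\mathcal Y}\lesssim(K\varepsilon)^\eta R^{-b/2}.$$
Take any point as the origin, and let $\ell$ be the tangent plane of $\bar\phi_j$ there. Since $|\nabla\bar\phi_j|\lesssim K^{1-\gamma}$ and $|\nabla^2\bar\phi_j|\lesssim K^{-\gamma}$,
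$$\|(\bar\phi_j-\ell)\circ\pi_R\|\lesssim K^{1-\gamma}\min\{1,R/K\}.$$
Telescope over dyadic $R$ and use (3.1). This gives $|\mathbb E\,E_j(\bar\phi_j)|\lesssim(K\varepsilon)^\eta K^{1-\gamma-b/2}$. Consequently,
$$|\mathbb E\Sigma|\lesssim\varepsilon^\eta K^{\eta+\gamma-1-b/2}\le\varepsilon^\eta K^{-\eta}.$$

*The variance.* By (III), $E_j(\bar\phi_j)(y)$ lies within $C(K\varepsilon)^\eta R^{-b}$ in $L^2$ of its conditional expectation given $\mathsf W$ on $\{|z-y|\le R,\ r\le R\}$. Its spatial covariance is therefore at most
$$C(K\varepsilon)^{2\eta}\langle\operatorname{dist}(y,y')\rangle^{-b},$$
with distance measured on the zoomed torus.

By Appendix A, $\bar P_j(0,\cdot)$ has density $\lesssim\langle y\rangle^{-d-\gamma}$, so its periodization is bounded. Each integral in $\Sigma$ thus has variance $\lesssim(K\varepsilon)^{2\eta}K^{\eta-\min\{b,d\}}$. Terms with $|j-j'|\ge4$ are independent. Since $\gamma-2\chi=a<2\gamma-2$,
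$$\operatorname{Var}\Sigma\lesssim\varepsilon^{2\eta}K^{3\eta+a-\min\{b,d\}}\le\varepsilon^{2\eta}K^{-2\eta}.$$
Choosing $K$ large and then $\delta$ small completes the proof. ∎

*Proof of Theorem 3.1.* The constants have been chosen in the order $m,R_0,M,A_0,K,\delta$, independently of $\varepsilon_0$ and $\lambda$. It remains to establish $\mathrm H(\varepsilon)$ and to start the induction.

Let $\varepsilon_1\le1$ be dyadic. If $\varepsilon_0\le\varepsilon<\varepsilon_1$, sum Lemma 3.2 over the links up to level $\varepsilon_1$, and interpolate with Lemma 2.1. On inputs of slope at most one, the centered flows at the two levels differ by at most $C\varepsilon_1^c$ in $\mathcal Y$. Choose $\varepsilon_1$ so that this is at most $\delta/2$.

It now suffices to prove the hypothesis with $\delta/2$ at all levels $\ge\varepsilon_1$, without using the induction. At these levels, the linear solution satisfies
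$$|X|+|\nabla X|\le\lambda W\langle x\rangle^{1/4},$$
where the moments of $W$ are bounded in terms of $\varepsilon_1$. The function $w=h-X$ solves $(\partial_t+\Lambda^\gamma)w=\frac12|\nabla w+\nabla X|^2$. If $\operatorname{Lip}\psi\le1$, then
$$\bar T_t\psi\pm\lambda t\big(\langle x\rangle+C(1+W)^4\big)$$
are a supersolution and a subsolution for $t\le1$. Thus $T_{0,t}\psi-\bar T_t\psi$ and $c_{0,t}$ are $O(\lambda)$ in $\mathcal Y$. Choose $\lambda_0$ accordingly. The induction starts at $\varepsilon_0=1$ and proceeds by halving $\varepsilon_0$. ∎

### 3.5. Convergence and global consequences

Fix $0<\lambda\le\lambda_0$ and a mollifier independent of time. Write $\hat T^\varepsilon_{s,t}=T_{s,t}-c_{s,t}$ and $c^\varepsilon(t)=c_{0,t}$.

**Proposition 3.7 (The limiting flow).** *Part 1 of Theorem 1.1 holds with $C_\varepsilon=c^\varepsilon(1)$.*

*Proof.* Summing Lemma 3.2 over dyadic levels shows that $\hat T^\varepsilon_{0,t}\phi$ converges in $L^2(\Omega;C(\mathbb T^d))$, for $t\le8$ and $\|\phi\|<\infty$. The rate is $\varepsilon^{\eta_1}$, and the limit does not depend on the mollifier.

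Lemma 2.1, zoomed, and (2.10) give
$$\hat T^\varepsilon_{s,s+u}\hat T^\varepsilon_{0,s}\phi-\hat T^\varepsilon_{0,s}\phi\preceq u^{\chi/4}.\tag{3.8}$$
Put $e^\varepsilon(t)=c^\varepsilon(t)-tc^\varepsilon(1)$. Then $e^\varepsilon(1)=0$ and
$$e^\varepsilon(s+u)-e^\varepsilon(s)-e^\varepsilon(u)=\mathbb E(\hat T^\varepsilon_{s,s+u}\hat T^\varepsilon_{0,s}0)(0).$$
The right side converges and is $O(u^{\chi/4})$. By dyadic subdivision, the functions $e^\varepsilon$ are uniformly Hölder and converge at dyadic times. They therefore converge uniformly on $[0,1]$.

Now $h^\varepsilon_t=\hat T^\varepsilon_{0,t}h_0+e^\varepsilon(t)$. For Lipschitz $h_0$, (3.8) and Kolmogorov's criterion make the convergence uniform on $[0,1]$. The maps are nonexpansive in the supremum norm. This extends the convergence to continuous data and, by conditioning and composition, to all finite times. The flow and comparison properties pass to the limit. ∎

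**Proposition 3.8 (The fixed point).** *Part 3 of Theorem 1.1 holds.*

*Proof.* Couple the tori by restricting one white noise on $\mathbb R\times\mathbb R^d\times(0,\infty)$ to centered cubes. At fixed $\varepsilon$, the linear solutions $X^L$ and their gradients converge locally, with uniformly bounded local moments. The difference $w=(h^L-X^L)-(h^{L'}-X^{L'})$ satisfies
$$\mathcal Lw\le\nabla h^L\cdot\nabla(X^L-X^{L'}),$$
where $\mathcal L$ is the linearization along $h^L$. By (2.11), (2.3) and symmetry, $h^L$ is locally Cauchy as $L\to\infty$.

Lemma 3.2 is uniform in $L$, so the limit $\varepsilon\to0$ also exists. Zooming changes only $(\varepsilon,L)$. This extends the construction to all times and proves self-similarity.

We next show that $\mathfrak h_1$ is not constant in space. Choose a Cameron–Martin direction $f$ which shifts $\zeta$ by $\mathbf 1_{[1-\tau,1]}(s)\psi(x)$, with $0\ne\psi\in C_c^\infty$. Gaussian integration by parts at the mollified level, (2.10) and the zoomed Lemma 2.2 give
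$$\mathbb E[\mathfrak h_1(x)\mathsf W(f)]=\lambda\tau(\psi(x)+o(1))\qquad(\tau\to0).$$
For small $\tau$, this depends on $x$.

Suppose that $F=\mathfrak h_1(0)$ is Gaussian with variance $v^2$. Let $F_n$ be its conditional expectation given the first $n$ Gaussian coordinates. Each $F_n$ is convex, being a limit of convex functions. By Jensen's inequality, $\mathbb Ee^{uF_n}\le e^{u^2v^2/2}$. Comparing with supporting hyperplanes as $u\to\infty$ gives $|\nabla F_n|\le v$. Thus equality holds for $F$ in the Gaussian Poincaré inequality, and $F$ lies in the first Wiener chaos. By stationarity and scaling, so does every $\mathfrak h_t(x)$.

Write $\mathfrak h_1(x)=\mathsf W(f_x)$ and $g(x)=\langle f_x,f_0\rangle$. The function $g$ is bounded, uniformly continuous and nonconstant. Shifting $\mathsf W$ by $uf_0$ adds $ug$ to $\mathfrak h_1$ and does not affect the later noise. Apply (2.4) and Lemma 2.3, with $A\asymp|u|^{1/2}$, to the approximating flows on $[1,2]$. In the limit, the mean of the shifted variable $\mathfrak h_2(0)$ is
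$$Q_1(ug)(0)+o(|u|).$$
After division by $u$, this tends to $\sup g$ as $u\to+\infty$ and to $\inf g$ as $u\to-\infty$. For a variable in the first chaos, the shifted mean is linear in $u$. This is a contradiction. ∎

## Appendix A. Auxiliary estimates

**The mollified equation.** The stable heat kernel satisfies $|\nabla p_t|\le Ct^{-1/\gamma}p_t$ and $p_1(x)\le C\langle x\rangle^{-d-\gamma}$; see [BJ07].

Since $\gamma>1$, Duhamel's formula for $\nabla(h-X)$ is a contraction in $L^\infty$ on short intervals, with smooth dependence on Lipschitz data. The maximum principle for this gradient and Gronwall's inequality give global existence, as in [DI06]. The difference of two solutions solves a linear equation with bounded drift, which gives comparison. Convex combinations of solutions are supersolutions, which gives convexity.

Galilean invariance follows from the substitution $x\mapsto x+t\nabla\ell$. It preserves the law of any spatially stationary noise that is white in time.

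For a bounded drift, the Duhamel series and the gradient bound on $p_t$ show that the transition density is at most $Cp_t$ on bounded time intervals.

**Spatial suprema.** If $\omega q>d$, summing over unit balls gives
$$\Big\|\sup_x\langle x/K\rangle^{-\omega}|F(x)|\Big\|_{L^q}\lesssim K^{d/q}\sup_x\Big\|\sup_{B(x)}|F|\Big\|_{L^q},\qquad K\ge1.$$

**Interpolation of derivatives.** For a smooth function $f$ from $[0,1]$ to a Banach space, the Landau–Kolmogorov inequality is
$$\|f^{(k)}\|_\infty\lesssim\|f\|_\infty^{1-k/l}\big(\|f\|_\infty+\|f^{(l)}\|_\infty\big)^{k/l},\qquad0<k<l.\tag{A.1}$$
Also, $\Delta^2_{2\tau}-4\Delta^2_\tau=\Delta^3_\tau(\Delta_\tau+4)$. Summing this identity over dyadic $\tau$, and arguing likewise for first differences, gives
$$\|f'(0)\|+\|f''(0)\|\lesssim\|f\|_\infty+\sup_\tau\tau^{-5/2}\|\Delta^3_\tau f\|_\infty.\tag{A.2}$$

**Lemma A.1.** *Let $(\mathcal G_j)$ be a filtration and $Z_1,\dots,Z_n\ge0$. Suppose that $Z_j$ is $\mathcal G_{j+4}$-measurable and $\mathbb P(Z_j>z\mid\mathcal G_j)\le\Pi(z)$, with $\Pi$ deterministic. Then*
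$$\mathbb P\Big(\sum_jZ_j>nz+12z'\Big)\le n\Pi(z')+(n\Pi(z))^4.$$

*Proof.* Either one term exceeds $z'$, or at least thirteen terms exceed $z$. In the second case, four of them have indices separated by at least four. Condition successively and sum over these indices. ∎
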